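\documentclass[a4paper, reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\pd}{\partial}
\newcommand{\lm}{\lambda}
\newcommand{\vac}{|0\rangle}
\newcommand{\SL}{\mathrm{SL}_2(\Z)}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}

\title{Boundedness of strongly rational vertex algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

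\begin{document}
\begin{abstract}
We show that Cardy's formula is an upper bound in every conformal weight: a strongly rational vertex algebra of effective central charge $\tilde c$ satisfies $\dim V_n\leq e^{2\pi\sqrt{\tilde c n/6}}$ for all $n$. Consequently, only finitely many characters occur once $\tilde c$ and the number of simple modules are bounded. We also show that the holomorphic vertex algebras of central charge $c$ are strongly generated in weights at most $c/4$ and are parametrized by an algebraic variety. In particular, H\"ohn's finiteness conjecture holds for them up to deformation.
\end{abstract}

\maketitle

\section{Introduction}

Let $V=\bigoplus_{n\geq0}V_n$ be a vertex operator algebra with $V_0=\C\vac$ and central charge $c$. It is called \emph{strongly rational} if it is self-dual, lisse and rational, and \emph{holomorphic} if moreover $V$ is its only simple module. The modules over a strongly rational vertex algebra form a modular tensor category \cite{Hu}, and their characters span a representation of $\SL$ \cite{Zhu}.

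The standard examples come from even lattices, integrable levels and exceptional $\W$-algebras \cite{McR}. Further ones have been found one family at a time. For instance, Creutzig, Fasquel, Kovalchuk, Linshaw and Nakatsuka \cite{CFKLN} proved that the minimal $\W$-algebra of $\mathfrak{so}_{2n}$ is strongly rational at the non-admissible level $-1$. They identify it with an orbifold by means of a theorem that recognizes it from its fields of weight at most two, and they expect such examples to be rare. For another recent family, see \cite{ER}.

This suggests a general principle: strongly rational vertex algebras of a given size should be few, and should be determined by their fields of small weight. For lattices, this is the classical fact that there are finitely many of given rank and determinant. H\"ohn \cite{Ho} conjectured the analogue for vertex algebras, namely that each \emph{genus}, given by a modular tensor category and a central charge, is finite; see also \cite{MR}. The basic case is that of holomorphic vertex algebras of a fixed central charge.

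The categorical side of this problem is understood, as there are finitely many modular tensor categories of each rank \cite{BNRW}. Much less is known about the algebras. Dong and Mason \cite{DM} bounded the rank of the Lie algebra $V_1$ by the \emph{effective central charge}
$$\tilde c=c-24h_{\min},$$
where $h_{\min}$ is the smallest conformal weight of a simple module. In the holomorphic case this leaves finitely many characters when $c<48$. Holomorphic vertex algebras are classified for $c\leq 24$, apart from those with $c=24$ and $V_1=0$; see \cite{HM} and references therein. To our knowledge, no general bound was available on $\dim V_2$, or on the weights of a set of generators.

In this paper, we obtain both kinds of bounds. The first one says that Cardy's asymptotic formula \cite{Ca} is never exceeded.

\begin{theorem}\label{thm:cardy}
Let $V$ be a strongly rational vertex algebra. Then, for all $n\geq0$,
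\begin{align*}
\dim V_n\leq \exp\Big(2\pi\sqrt{\tilde c\,n/6}\Big).
\end{align*}
\end{theorem}

The constant in the exponent is optimal. We call $V$ \emph{positive} if its other simple modules have positive conformal weights, as happens for unitary theories.

\begin{theorem}\label{thm:characters}
Fix $r\in\Z_{>0}$ and $C>0$. The strongly rational vertex algebras with at most $r$ simple modules and $\tilde c\leq C$ have only finitely many characters. For the positive ones, the same holds for the characters of all simple modules.
\end{theorem}

Neither hypothesis can be dropped, as is shown by the lattices of rank one and by the lattices $E_8^{\oplus k}$. For holomorphic vertex algebras, we can pass from the characters to the algebras themselves. Recall that their central charges are non-negative multiples of $8$.

\begin{theorem}\label{thm:generators}
A holomorphic vertex algebra of central charge $c$ is strongly generated by its fields of weight at most $c/4$.
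\end{theorem}

\begin{theorem}\label{thm:family}
For every $c$, there is a family of vertex operator algebras over a complex algebraic variety whose fibers are, up to isomorphism, exactly the holomorphic vertex algebras of central charge $c$. In particular, these fall into finitely many deformation classes.
\end{theorem}

Here varieties are reduced and of finite type, but possibly disconnected. (See \S\ref{sec:families} for the definition of a family.) For example, every vertex algebra of moonshine type is strongly generated in weights at most six, and there are finitely many up to deformation. Theorem \ref{thm:family} has the following consequences.

\begin{corollary}\label{cor:uniform}
Among the holomorphic vertex algebras $V$ of central charge $c$,
\begin{enumerate}
\item $\dim V/C_2(V)$ and the number of connected components of $\mathrm{Aut}(V)$ are bounded;
\item the number of isomorphism classes is either finite or uncountable.
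\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor:genus}
Let $\sC$ be a modular tensor category whose reverse is the module category of some positive strongly rational vertex algebra. Then the positive members of a genus $(\sC,c)$ all occur as fibers of one family over an algebraic variety.
\end{corollary}

Theorem \ref{thm:cardy} follows from the tensor power trick, once we know that half of $V_n^{\otimes k}$ embeds into the weights at most $nk^2$. Theorem \ref{thm:generators} comes from the order of vanishing of a two-point function on the torus. The idea that modular invariance forces relations in $V$ appears in the work of Gaberdiel and Keller \cite{GK}, and the Wronskian argument used for Theorem \ref{thm:characters} is that of \cite{MMS,Ma}. Bounds on the number of states were obtained in \cite{HSC} for unitary conformal field theories of small central charge, by a different method.

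\subsection*{Future directions}
We do not prove H\"ohn's conjecture in its exact form. By Corollary \ref{cor:uniform}, in the holomorphic case it is now equivalent to the countability of the set of isomorphism classes. It would follow, for instance, if every holomorphic vertex algebra were defined over $\overline{\mathbb{Q}}$. What remains is thus a rigidity statement, analogous to Ocneanu rigidity for fusion categories.

We also expect Theorem \ref{thm:family} to hold in the generality of Theorem \ref{thm:characters}. The missing ingredient there is a uniform bound on the weights of strong generators in the presence of other modules.

\subsection*{Organization of the paper}
In \S\ref{sec:cardy} we prove Theorems \ref{thm:cardy} and \ref{thm:characters}, and in \S\ref{sec:generators} we prove Theorem \ref{thm:generators}. These results are combined in \S\ref{sec:families} to give Theorem \ref{thm:family} and its corollaries. Appendix \ref{appendix} contains the construction of vertex algebras from operator product data used there.

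\section{The Cardy bound}\label{sec:cardy}

\subsection{Preliminary}
All vertex operator algebras are assumed to be of the form $V=\bigoplus_{n\geq0}V_n$ with $V_0=\C\vac$ and $\dim V_n<\infty$. We write
$$Y(a,z)=a(z)=\sum_{j\in\Z}a_{(j)}z^{-j-1},\qquad \omega(z)=\sum_{j\in\Z}L_jz^{-j-2},\qquad \pd=L_{-1},$$
where $\omega$ is the conformal vector, and we set $V_{\leq N}=\bigoplus_{n\leq N}V_n$. Let $\langle v\rangle$ denote the coefficient of $\vac$ in $v\in V$. For homogeneous $a_i$, the correlation function
$$\langle a_1(z_1)\cdots a_k(z_k)\vac\rangle$$
is the expansion in $|z_1|>\dots>|z_k|$ of a rational function. This function does not depend on the order of the fields, and it is translation invariant. Its only poles are at $z_i=z_j$, and they have order at most $\wt a_i+\wt a_j$.

We call $V$ \emph{self-dual} if it has a non-degenerate invariant bilinear form $(\cdot,\cdot)$. Such a form is symmetric, we normalize it by $(\vac,\vac)=1$, and invariance means
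\begin{align}\label{eq:invariance}
(a(z)u,v)=\big(u,\,Y(e^{zL_1}(-z^{-2})^{L_0}a,z^{-1})v\big).
\end{align}
By \cite{Li94}, $V$ is self-dual if and only if it is simple and $L_1V_1=0$. We will also use the bilinear form $B$ on $V_n$ defined by
\begin{align*}
a_{(2n-1)}b=B(a,b)\vac,\qquad a,b\in V_n.
\end{align*}

\begin{lemma}\label{lem:B}
If $V$ is self-dual, then $B$ is non-degenerate on every $V_n$.
\end{lemma}
\begin{proof}
Let $n\geq1$ and $Q_m=V_m\cap\ker L_1$. Since $L_1V_1=0$, we have $V_n=\bigoplus_{m=1}^n\pd^{n-m}Q_m$, and this decomposition is orthogonal for $(\cdot,\cdot)$. Hence $(\cdot,\cdot)$ is non-degenerate on each $Q_m$. For $a\in Q_m$ and $b\in V$, \eqref{eq:invariance} gives
\begin{align}\label{eq:twopoint}
\langle a(z)b\rangle=(-1)^mz^{-2m}(e^{\pd/z}a,b).
\end{align}
For $b\in Q_{m'}$, we get $\langle a(z)b(w)\vac\rangle=(-1)^m\delta_{m,m'}(a,b)(z-w)^{-2m}$. By differentiating, we see that the summands $\pd^{n-m}Q_m$ are orthogonal for $B$, and that $B(\pd^{n-m}a,\pd^{n-m}b)$ is a fixed non-zero multiple of $(a,b)$ for $a,b\in Q_m$.
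\end{proof}

\subsection{Products of fields}
The following inequality needs neither rationality nor the lisse condition.

\begin{proposition}\label{prop:power}
Let $V$ be self-dual. For all $n,k\geq1$,
\begin{align*}
(\dim V_n)^k\leq 2\dim V_{\leq nk^2}.
\end{align*}
\end{proposition}
\begin{proof}
Fix complex numbers $z=(z_1,\dots,z_k)$ with $|z_1|>\dots>|z_k|>0$. For $x=a_1\otimes\dots\otimes a_k\in V_n^{\otimes k}$, write $x(z)=a_1(z_1)\cdots a_k(z_k)$, and extend this notation linearly. Let $\Phi_N(x)\in V_N$ be the component of weight $N$ of $x(z)\vac$. It is the value at $z$ of a rational function that is homogeneous of degree $N-kn$. Set
$$K=\bigcap_{N\leq nk^2}\ker\Phi_N\subset V_n^{\otimes k}.$$
We claim that $K$ is isotropic for $B^{\otimes k}$.

For $x,x'\in V_n^{\otimes k}$, consider the rational function of one variable
$$F(\lm)=\langle x(\lm z)\,x'(z)\vac\rangle.$$
By the bound on the orders of the poles,
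$$P(\lm)=F(\lm)\prod_{i,j=1}^k(\lm z_i-z_j)^{2n}$$
is a Laurent polynomial. Summing over intermediate weights and using homogeneity, we obtain the Laurent expansions
\begin{align*}
F(\lm)&=\sum_{N\geq0}\lm^{N-kn}\,\langle x'(z)\Phi_N(x)\rangle&&(|\lm|\ll1),\\
F(\lm)&=\sum_{N\geq0}\lm^{-N-kn}\,\langle x(z)\Phi_N(x')\rangle&&(|\lm|\gg1).
\end{align*}
Now suppose that $x,x'\in K$. By the first expansion, all exponents in $P$ are greater than $nk^2-kn$. By the second, they are all less than $2nk^2-nk^2-kn=nk^2-kn$. Hence $F=0$.

On the other hand, $(y-w)^{2n}a(y)a'(w)$ specializes at $y=w$ to the scalar $B(a,a')$, for $a,a'\in V_n$. As the $z_i$ are distinct and non-zero, it follows that
$$\lim_{\lm\to1}F(\lm)\prod_{i=1}^k(\lm z_i-z_i)^{2n}=B^{\otimes k}(x,x').$$
Thus $B^{\otimes k}(x,x')=0$, which proves the claim.

By Lemma \ref{lem:B}, $K$ has codimension at least $\frac12(\dim V_n)^k$. Since $V_n^{\otimes k}/K$ embeds into $V_{\leq nk^2}$, we are done.
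\end{proof}

\begin{corollary}\label{cor:growth}
Let $V$ be self-dual. For all $n\geq1$,
\begin{align*}
\frac{\log\dim V_n}{\sqrt n}\leq\limsup_{N\to\infty}\frac{\log\dim V_N}{\sqrt N}.
\end{align*}
\end{corollary}
\begin{proof}
Take logarithms in Proposition \ref{prop:power}, divide by $k\sqrt n$, and let $k\to\infty$.
\end{proof}

\begin{remark}
The proof of Proposition \ref{prop:power} uses self-duality only through the non-degeneracy of $B$ on $V_n$. Under that hypothesis, it applies without change to $\frac12\Z_{\geq0}$-graded vertex algebras, such as the minimal $\W$-algebras of \cite{CFKLN}.
\end{remark}

\subsection{Proof of Theorem \ref{thm:cardy}}
Let $V$ be strongly rational, with simple modules $M_0=V,M_1,\dots$, conformal weights $h_j$, and characters
$$\chi_j(\tau)=\tr_{M_j}q^{L_0-c/24},\qquad q=e^{2\pi i\tau}.$$
The numbers $c$ and $h_j$ are rational \cite{DLM}. By \cite{Zhu}, the $\chi_j$ are holomorphic on the upper half-plane and span an $\SL$-invariant space. In particular,
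\begin{align}\label{eq:S}
\chi_0(-1/\tau)=\sum_jS_{0j}\,\chi_j(\tau).
\end{align}
The leading exponent of $\chi_j$ is at least $-\tilde c/24$. Hence there is a constant $A$ such that
$$\dim V_N\;e^{-2\pi t(N-c/24)}\leq\chi_0(it)\leq A\,e^{2\pi\tilde c/(24t)}\qquad(0<t\leq1,\ N\geq0).$$
Taking $N=0$ and $t\to0$ shows that $\tilde c\geq0$. For $c'>\tilde c$ and large $N$, the choice $t=\sqrt{c'/(24N)}$ gives
$$\log\dim V_N\leq2\pi\sqrt{c'N/6}+O(1).$$
So the right-hand side in Corollary \ref{cor:growth} is at most $2\pi\sqrt{\tilde c/6}$, and the theorem follows. \qed

\smallskip
If $V$ is holomorphic, then $\chi_0(it)\sim e^{2\pi c/(24t)}$ as $t\to0$. Hence the constant $2\pi/\sqrt6$ cannot be lowered.

\subsection{Proof of Theorem \ref{thm:characters}}
We first recall a standard bound on orders of vanishing \cite{MMS,Ma}.

\begin{lemma}\label{lem:wronskian}
Let $\mathcal{E}$ be an $\SL$-invariant space of holomorphic functions on the upper half-plane, of dimension $d$. Suppose that it is spanned by convergent series in $q^{\mu}\C[[q]]$, for various real $\mu\geq-C/24$. Then the leading exponent of any non-zero element of $\mathcal{E}$ is at most
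$$\Lambda(d,C)=\frac{d(d-1)}{12}+\frac{(d-1)C}{24}.$$
\end{lemma}
\begin{proof}
Choose a basis with distinct leading exponents $\mu_1,\dots,\mu_d$. Every non-zero element of $\mathcal{E}$ has one of these as its leading exponent. The Wronskian of the basis has leading exponent $\sum\mu_i$, and it transforms with weight $d(d-1)$ and a character of $\SL$. The valence formula for its twelfth power gives $\sum\mu_i\leq d(d-1)/12$. It remains to use $\mu_i\geq-C/24$.
\end{proof}

Put $\Lambda=\Lambda(2r,C)$, and let $V$ be as in Theorem \ref{thm:characters}. Since $\chi_0$ has leading exponent $-c/24$, the lemma gives
$$-24\Lambda\leq c\leq\tilde c\leq C.$$
The modular tensor category of $V$ determines $c$ modulo $4$, the $h_j$ modulo $1$, and the matrix $S$ up to a sign \cite{Hu,DLN}. There are finitely many such categories of rank at most $r$ \cite{BNRW}. Hence $c$ takes finitely many values, and all the exponents in the $\chi_j$ lie in $\frac1D\Z$ for some $D=D(r)$.

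Now apply Lemma \ref{lem:wronskian} to the span of the characters of two such vertex algebras. We see that each character is determined by its terms of exponent at most $\Lambda$. For $\chi_0$, the coefficients of these terms are non-negative integers, bounded by Theorem \ref{thm:cardy}. This proves the first assertion.

If $V$ is positive, then $S_{0j}>0$ for all $j$ \cite{DJX}. Evaluating \eqref{eq:S} at $\tau=i$ gives $\chi_j(i)\leq\chi_0(i)/S_{0j}$. The right-hand side takes finitely many values, so the coefficients of $\chi_j$ in exponents at most $\Lambda$ are bounded as well. This completes the proof. \qed

\section{Strong generators}\label{sec:generators}

Throughout this section, $V$ is holomorphic of central charge $c\geq8$. (For $c=0$ we have $V=\C$.)

\subsection{Generalities}
We use the following results of Zhu \cite[\S\S4--5]{Zhu}. The fields
$$Y(e^{wL_0}a,e^w-1)=\sum_{j\in\Z}a[j]w^{-j-1}$$
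define a second vertex operator algebra structure on $V$, with weight spaces $V_{[n]}\subset V_{\leq n}$. Taking the component of weight $n$ is an isomorphism $V_{[n]}\to V_n$, and the primary vectors of $V_n$ lie in $V_{[n]}$.

For $v\in V_{[m]}$, let $Z(v,\tau)=\tr_Vo(v)q^{L_0-c/24}$, where $o(v)$ is the weight-preserving mode of $v$. Since $V$ is holomorphic, $\eta(\tau)^cZ(v,\tau)$ is a holomorphic modular form for $\SL$ of weight $m+c/2$.

For $a,b\in V$, the two-point function
$$F(w,\tau)=\tr_VY(e^{wL_0}a,e^w)\,Y(b,1)\,q^{L_0-c/24}$$
converges for $1<|e^w|<|q|^{-1}$. It extends to an elliptic function of $w$ for the lattice $2\pi i(\Z+\tau\Z)$, with poles only at lattice points. Its Laurent expansion at $w=0$ is
\begin{align}\label{eq:laurent}
F(w,\tau)=\sum_{j\in\Z}Z(a[j]b,\tau)\,w^{-j-1}.
\end{align}

We evaluate this function at the half-period $w=-\pi i\tau$. Let $P_N\colon V\to V_N$ be the projection, and set
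$$t_{N,N'}(a,b)=\tr_{V_N}\big(P_N\,a(1)\,P_{N'}\,b(1)\big).$$
Since $Y(e^{wL_0}a,e^w)=e^{wL_0}a(1)e^{-wL_0}$, we have
\begin{align}\label{eq:G}
G(a,b):=\eta(\tau)^cF(-\pi i\tau,\tau)=\prod_{j\geq1}(1-q^j)^c\sum_{N,N'\geq0}t_{N,N'}(a,b)\,q^{(N+N')/2}.
\end{align}

\begin{lemma}\label{lem:valence}
Let $a,b\in V_{[n]}$. If $G(a,b)\neq0$, then its order of vanishing in $q^{1/2}$ is at most $n/2+c/8$.
\end{lemma}
\begin{proof}
Let $\wp$ be the Weierstrass function of the lattice, with invariants $g_2,g_3$. We give $\wp,\wp',\wp'',g_2,g_3$ their usual weights $2,3,4,4,6$. By \eqref{eq:laurent}, the coefficient of $w^m$ in $\eta^cF$ is a modular form of weight $2n+m+c/2$, since $a[j]b\in V_{[2n-j-1]}$. An elliptic function with poles only at lattice points is a linear combination of $1,\wp,\wp',\wp'',\dots$, which is read off from its polar and constant terms. Hence $\eta^cF$ is a homogeneous polynomial of weight $2n+c/2$ in $\wp,\wp',g_2,g_3$.

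At a half-period we have
$$\wp'=0,\qquad g_2=12\wp^2-2\wp'',\qquad g_3=4\wp^3-g_2\wp.$$
Thus $G(a,b)$ is a homogeneous polynomial of weight $2n+c/2$ in the values of $\wp$ and $\wp''$ at $w=-\pi i\tau$. From
$$\wp(w)=\frac1{12}+\sum_{m\in\Z}\frac{q^me^w}{(1-q^me^w)^2}-2\sum_{m\geq1}\frac{q^m}{(1-q^m)^2},$$
these values are $\frac1{12}+O(q^{1/2})$ and $2q^{1/2}+O(q)$, respectively. So the order of vanishing of $G(a,b)$ is the smallest power of $\wp''$ that occurs in the polynomial. This power is at most $(2n+c/2)/4$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:generators}}
Let $C_1(V)$ be the span of $\pd V$ and of the vectors $a_{(-1)}b$ with $a,b$ of positive weight. It contains $a_{(j)}b$ for all $a,b\in V$ and $j\leq-2$. A graded subspace $E\subset\bigoplus_{n>0}V_n$ strongly generates $V$ if and only if $E+C_1(V)=\bigoplus_{n>0}V_n$ \cite{Li05}. So we must show that $V_n\subset C_1(V)$ for $n>c/4$.

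Suppose that $n>c/4$ and that $0\neq\phi\in V_n$ is orthogonal to $C_1(V)$. Note that $n\geq3$. For $j\geq1$ we have $L_{-j}V_{n-j}\subset C_1(V)$, and therefore $L_j\phi=0$. Thus $\phi$ is primary, and $\phi\in V_{[n]}$.

We first show that $\phi$ has almost no matrix elements between low weights. Let $v\in V_{N'}$ and $v'\in V_N$. Skew-symmetry and \eqref{eq:invariance} give
$$(v',\phi(z)v)=\big(e^{zL_1}v',v(-z)\phi\big)=\big(Y(e^{-zL_1}(-z^{-2})^{L_0}v,-z^{-1})\,e^{zL_1}v',\,\phi\big).$$
The right-hand side is a linear combination of terms $(u_{(j)}u',\phi)$, where
$$u=L_1^iv,\qquad u'=L_1^{i'}v',\qquad j=N+N'-i-i'-n-1.$$
If $N+N'<n$, then $j\leq-2$ in all of them. If $N+N'=n$, the only other term is $(v_{(-1)}v',\phi)$, which vanishes when $N,N'>0$. Therefore
\begin{align}\label{eq:vanishing}
P_N\,\phi(1)\,P_{N'}=0\qquad\text{if }N+N'\leq n\text{ and }(N,N')\neq(0,n),(n,0).
\end{align}

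Now choose $b\in V_{[n]}$ with $(\phi,b)\neq0$. We compute the two remaining traces by \eqref{eq:twopoint}, using that $\phi$ is orthogonal to $\pd V$ and that $b\in V_{\leq n}$:
\begin{align*}
t_{0,n}(\phi,b)&=\langle\phi(1)P_ne^{\pd}b\rangle=(-1)^n(\phi,b),\\
t_{n,0}(\phi,b)&=\langle b(1)\phi\rangle=\langle\phi(-1)b\rangle=(-1)^n(\phi,b).
\end{align*}
Together with \eqref{eq:G} and \eqref{eq:vanishing}, this yields
$$G(\phi,b)=2(-1)^n(\phi,b)\,q^{n/2}+O(q^{(n+1)/2}).$$
By Lemma \ref{lem:valence}, we get $n\leq n/2+c/8$, that is, $n\leq c/4$. This contradiction completes the proof. \qed

\section{Families}\label{sec:families}

\subsection{Generalities}
A \emph{family} of vertex operator algebras over a variety $X$ consists of vector bundles $\mathcal{V}_n$ ($n\geq0$), sections $\vac$ of $\mathcal{V}_0$ and $\omega$ of $\mathcal{V}_2$, and bundle maps
$$\mathcal{V}_m\otimes\mathcal{V}_n\to\mathcal{V}_{m+n-j-1}\qquad(j\in\Z)$$
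that make every fiber a vertex operator algebra. \emph{Deformation equivalence} is the equivalence relation generated by being fibers of a family of strongly rational vertex algebras over a connected variety.

Recall that $C_2(V)$ is the span of the vectors $a_{(-2)}b$, and that $V$ is lisse if the commutative algebra $R_V=V/C_2(V)$ is finite-dimensional. Strong generators of $V$ generate $R_V$. Zhu's algebra is $A(V)=V/\bigcup_NO_N(V)$, where $O_N(V)\subset V_{\leq N}$ is spanned by the vectors
$$a\circ b=\sum_{i\geq0}\binom{\wt a}{i}a_{(i-2)}b,\qquad \wt a+\wt b+1\leq N.$$
If $V$ is holomorphic, then $A(V)=\C$. The converse is a special case of the following result.

\begin{theorem}[{\cite[Main Theorem 3]{McR}}]\label{thm:mcrae}
A self-dual lisse vertex operator algebra with semisimple Zhu algebra is rational.
\end{theorem}

\subsection{Proof of Theorem \ref{thm:family}}
We may assume that $c\geq8$. Since $\tilde c=c$, Theorem \ref{thm:characters} leaves finitely many characters. So it suffices to treat the class $\mathcal{S}$ of holomorphic vertex algebras with one given character
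$$\chi=\sum_{n\geq0}d_nq^{n-c/24}.$$
As $\eta^c\chi$ is a modular form of weight $c/2$, the character of a holomorphic vertex algebra of central charge $c$ is determined by the $d_n$ with $n\leq c/24$.

Put $d=c/4$. Take a graded vector space $E=\bigoplus_{n=1}^dE_n$ with $\dim E_n=d_n$, and a non-zero vector $\omega\in E_2$. By Theorem \ref{thm:generators}, every member of $\mathcal{S}$ is strongly generated by a copy of $E$ in which $\omega$ is the conformal vector. Proposition \ref{prop:closure} then provides an affine variety $Y$ and self-dual vertex operator algebras $V_\theta$ ($\theta\in Y$) of central charge $c$, strongly generated by $E$. The set
$$X=\{\theta\in Y\mid V_\theta\in\mathcal{S}\}$$
is dense in $Y$, and every member of $\mathcal{S}$ occurs over it. We show that $X$ is open.

The dimension of $(V_\theta)_n$ is the rank of a matrix of regular functions on $Y$, and it equals $d_n$ on a dense subset. Hence it is at most $d_n$ everywhere, and
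$$Y_N=\{\theta\in Y\mid\dim(V_\theta)_n=d_n\text{ for all }n\leq N\}$$
is open and contains $X$. Over $Y_N$, the spaces $(V_\theta)_n$ with $n\leq N$ form vector bundles, and the products among them are bundle maps.

Let $\theta_0\in X$ and $V=V_{\theta_0}$. Choose $N$ such that $V_n\subset C_2(V)$ for all $n>N$. Since $a\circ b$ has top component $a_{(-2)}b$, it follows that
\begin{align}\label{eq:reduction}
V_{\leq N'}=V_{\leq N}+O_{N'}(V)\qquad(N'\geq N).
\end{align}
As $A(V)=\C$, we can choose $N'\geq N+d$ with $V_{\leq N}\subset\C\vac+O_{N'}(V)$. Then the following conditions hold at $\theta=\theta_0$:
\begin{enumerate}
\item[(a)] $(V_\theta)_n\subset C_2(V_\theta)$ for $N<n\leq N+d$;
\item[(b)] $(V_\theta)_{\leq N'}=\C\vac+O_{N'}(V_\theta)$.
\end{enumerate}
Both say that certain maps of vector bundles over $Y_{N'}$ are surjective at $\theta$. So they hold on an open neighborhood of $\theta_0$ in $Y_{N'}$.

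Let $\theta$ lie in this neighborhood. The algebra $R_{V_\theta}$ is generated in degrees at most $d$, so by (a) it vanishes in all degrees greater than $N$. Thus $V_\theta$ is lisse and satisfies \eqref{eq:reduction}. By (b), its Zhu algebra is spanned by the unit, and it is non-zero because it acts on $\C\vac$. By Theorem \ref{thm:mcrae}, $V_\theta$ is holomorphic. Its character agrees with $\chi$ in weights up to $N'\geq c/24$, and therefore equals $\chi$. Hence $\theta\in X$.

So $X$ is a quasi-affine variety contained in every $Y_N$, and the $V_\theta$ form a family over it. The disjoint union of these varieties over the finitely many characters is the required base. It has finitely many connected components, which gives the last assertion. \qed

\subsection{Proof of Corollary \ref{cor:uniform}}
Fix a character, and keep the notation above. The subsets of $X$ on which (a) holds are open, they increase with $N$, and they cover $X$. Since $X$ is Noetherian, one of them is all of $X$. This bounds $\dim R_V$.

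For $\theta,\theta'\in X$, a graded linear map $g\colon E\to V_{\theta'}$ extends to the space $F$ of Appendix \ref{appendix}, polynomially in $g$. The kernels of the maps $F\to V_\theta$ form subbundles in each weight. It is therefore a closed condition on $(\theta,\theta',g)$ that this extension descend to a homomorphism $V_\theta\to V_{\theta'}$ preserving $\omega$. Such a homomorphism is injective because $V_\theta$ is simple, and bijective because the characters agree. Thus the isomorphisms between fibers form a variety $\mathcal{I}\to X\times X$.

The fibers of $\mathcal{I}$ over the diagonal are the automorphism groups. The fibers of a morphism of varieties have a bounded number of connected components, and this proves (1).

By Chevalley's theorem applied to $\mathcal{I}$, each isomorphism class is a constructible subset of $X$. Suppose that there are countably many. An irreducible complex variety is not a countable union of proper closed subsets. So every irreducible closed subset of $X$ has a dense open subset contained in a single class. By Noetherian induction there are finitely many classes, and this proves (2). \qed

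\subsection{Proof of Corollary \ref{cor:genus}}
Fix a positive strongly rational vertex algebra $W$ whose ribbon category of modules is the reverse of $\sC$. Let $V$ be a positive member of the genus, and let $M_j\mapsto W_j$ be the resulting bijection between simple modules. Then
$$H=\bigoplus_jM_j'\otimes W_j,$$
where $M_j'$ is the contragredient of $M_j$, is a simple extension of $V\otimes W$ \cite{CKM}. By positivity, $H_0=\C\vac$. The extension is strongly rational \cite{CMSY}, and it is holomorphic because it corresponds to a Lagrangian algebra. The commutant of $W$ in $H$ is $V$.

Let $\{H_\theta\}_{\theta\in X}$ be the family of Theorem \ref{thm:family} for the central charge $c+c_W$. Consider the pairs $(\theta,\iota)$, where $\iota\colon W\to H_\theta$ is a grading-preserving homomorphism with $L_1\iota(\omega_W)=0$. As $W$ is finitely generated, these pairs form a closed subvariety $X'$ of a vector bundle over $X$.

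For each such pair, $H_\theta$ is a direct sum of simple $W$-modules \cite{ABD}. So $L_0^W=\iota(\omega_W)_{(1)}$ is semisimple, with eigenvalues in a fixed countable set. Its characteristic polynomial on $(H_\theta)_n$ is therefore constant on the connected components of $X'$, and its kernel is a subbundle. By the positivity of $W$, this kernel is the commutant of $W$, which is a vertex operator algebra with conformal vector $\omega-\iota(\omega_W)$ \cite{FZ}. These commutants form the required family over $X'$. \qed

\appendix
\section{Vertex algebras from operator product data}\label{appendix}

Let $E=\bigoplus_{n\geq1}E_n$ be a finite-dimensional graded vector space, with a vector $\omega\in E_2$. Let $F$ be the tensor algebra on $t^{-1}E[t^{-1}]$. We write its monomials as
$$e^1_{(-l_1)}\cdots e^k_{(-l_k)}\vac,\qquad l_i\geq1,$$
with $e^i\in E$ homogeneous. Such a monomial has \emph{weight} $\sum(\wt e^i+l_i-1)$, \emph{degree} $\sum\wt e^i$ and \emph{length} $k$. The weight spaces $F_n$ are finite-dimensional, and we identify $e\in E$ with $e_{(-1)}\vac$.

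\begin{proposition}\label{prop:closure}
Let $\mathcal{S}$ be a class of self-dual vertex operator algebras of central charge $c$. Suppose that each is strongly generated by the image of a graded linear map from $E$ sending $\omega$ to the conformal vector. Then there are an affine variety $Y$ and, for $\theta\in Y$, a self-dual vertex operator algebra $V_\theta=F/I_\theta$ of central charge $c$, strongly generated by $E$, with the following properties.
\begin{enumerate}
\item Every member of $\mathcal{S}$ is isomorphic to some $V_\theta$, and the points that occur in this way are dense in $Y$.
\item The space $I_\theta\cap F_n$ is the radical of a bilinear form on $F_n$ that depends polynomially on $\theta$.
\item The products of $V_\theta$ are induced by operations on $F$ that depend polynomially on $\theta$.
\end{enumerate}
In particular, on an open subset where $\dim(V_\theta)_n$ is constant for all $n\leq N$, these spaces form vector bundles and the products among them are bundle maps.
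\end{proposition}
\begin{proof}
Let $\mathbb{A}$ be the space of sequences $\theta=(\theta_j)_{j\geq0}$, where $\theta_j\in\Hom(E\otimes E,F)$ lowers the weight by $j+1$. It is finite-dimensional. For $\theta\in\mathbb{A}$, we define bilinear operations $u_{(m)}w$ on $F$ as follows.

Set $\vac_{(m)}w=\delta_{m,-1}w$. For $e\in E$ and $m<0$, let $e_{(m)}$ be left multiplication. For $m\geq0$, set $e_{(m)}\vac=0$ and
\begin{align}\label{eq:commutator}
e_{(m)}\big(e'_{(-l)}w\big)=e'_{(-l)}\big(e_{(m)}w\big)+\sum_{j\geq0}\binom mj\theta_j(e,e')_{(m-l-j)}w.
\end{align}
Finally, for $u=e_{(-l)}u'$ and $m\in\Z$, set
\begin{align}\label{eq:iterate}
u_{(m)}w=\sum_{i\geq0}(-1)^i\binom{-l}{i}\Big(e_{(-l-i)}\big(u'_{(m+i)}w\big)-(-1)^l\,u'_{(m-l-i)}\big(e_{(i)}w\big)\Big).
\end{align}
The sums are finite because $F$ has no negative weights.

These formulas define $u_{(m)}w$, as an element of degree at most $D=\deg u+\deg w$, by induction on $D$. Indeed, the monomials in $\theta_j(e,e')$ have degree less than $\wt e+\wt e'$. So \eqref{eq:commutator} involves only smaller values of $D$. For a given $D$, \eqref{eq:iterate} then applies by induction on the length of $u$. The resulting operations are polynomial in $\theta$, and they have the usual weights.

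For $V\in\mathcal{S}$, the map $E\to V$ extends to a surjection $\pi\colon F\to V$. Choose $\theta$ such that $\pi\theta_j(e,e')=\pi(e)_{(j)}\pi(e')$. Then $\pi$ intertwines all the operations, because \eqref{eq:commutator} and \eqref{eq:iterate} hold in every vertex algebra. Let $X_0\subset\mathbb{A}$ be the set of points obtained in this way, and let $Y$ be its Zariski closure.

For $\theta\in Y$, let $I_\theta$ be the largest graded subspace of $\bigoplus_{n>0}F_n$ that is stable under all left and right products. A homogeneous vector lies in $I_\theta$ if and only if it, and all its iterated products with elements of $F$, have zero component in $F_0$. For $\theta\in X_0$ we have $I_\theta=\ker\pi$, since $V$ is simple.

Each axiom of a vertex operator algebra of central charge $c$ on $F/I_\theta$ says that certain vectors of $F$, polynomial in $\theta$, lie in $I_\theta$. So does the condition $L_1(F/I_\theta)_1=0$. By the description of $I_\theta$, these are polynomial equations in $\theta$. They hold on $X_0$, hence on $Y$. Thus $V_\theta=F/I_\theta$ is a vertex operator algebra, and it is simple by the maximality of $I_\theta$. It is therefore self-dual. This proves (1) and (3).

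By Lemma \ref{lem:B}, $I_\theta\cap F_n$ is the radical of the form sending $(u,u')$ to the coefficient of $\vac$ in $u_{(2n-1)}u'$. This proves (2). The last assertion follows, because a matrix of regular functions of constant rank on a variety has a locally free kernel and cokernel.
\end{proof}

\end{document}
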